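\documentclass[11pt,a4paper]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[left=25mm, top=25mm, bottom=25mm, right=25mm]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\la}{\operatorname{la}}
\newcommand{\dla}{\operatorname{dla}}

\begin{document}
\title{Linear arboricity of graphs up to a polylogarithmic term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A linear forest is a graph whose components are paths. The linear arboricity $\la(G)$ of a graph $G$ is the minimum number of linear forests that partition its edges. The Linear Arboricity Conjecture of Akiyama, Exoo and Harary asserts that $\la(G)\le\lceil(\Delta+1)/2\rceil$, where $\Delta$ is the maximum degree of $G$. We prove that $\la(G)\le \Delta/2+O(\log^4\Delta)$. The best previous error term depending only on $\Delta$ was $O(\sqrt{\Delta}\log^4\Delta)$, and an error term $O(\log n)$ was known for graphs with $n$ vertices. Our result follows from a theorem about orientations: every digraph with in-degrees and out-degrees at most $d$ decomposes into $d+O(\log^4 d)$ directed linear forests. The main tool is a vertex-splitting theorem for regular bipartite graphs. It splits such a graph into two parts that have spanning subgraphs of nearly the expected degree, which are regular up to a polylogarithmic error. It assumes nothing about the order or the expansion of the graph.
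\end{abstract}

\section{Introduction}

Graphs in this paper are finite and simple. Digraphs are finite and have no loops or parallel arcs, but may have opposite arcs. For a vertex $v$ of a digraph $D$, we write $N_D^+(v)$ and $N_D^-(v)$ for its out-neighbourhood and in-neighbourhood, and $d_D^+(v)$ and $d_D^-(v)$ for their sizes. We denote by $\Delta(D)$ the largest in-degree or out-degree of $D$. We say $D$ is {\em $d$-regular} if all its in-degrees and out-degrees equal $d$. Logarithms are natural.

A graph of maximum degree $\Delta$ has an orientation $D$ with $\Delta(D)\le\lceil\Delta/2\rceil$. On the other hand, every acyclic orientation of a $\Delta$-regular graph has a vertex of out-degree $\Delta$. So acyclicity may cost a factor of two. Zhou, Zhu and Zhu \cite{ZZZ} reduce this cost by putting weights on the arcs, which lets more orientations count as acyclic while keeping their consequences for colouring. Here we keep the usual notion of acyclicity, and allow the orientation to be divided into acyclic pieces, each of in-degree and out-degree at most one.

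\begin{definition}
A {\em linear forest} is a graph whose components are paths. The {\em linear arboricity} $\la(G)$ of a graph $G$ is the minimum number of colours in an edge colouring of $G$ in which each colour class is a linear forest.
\end{definition}

\begin{definition}
A {\em directed linear forest} is an acyclic digraph $F$ with $\Delta(F)\le 1$. The {\em directed linear arboricity} $\dla(D)$ of a digraph $D$ is the minimum number of directed linear forests that partition $E(D)$.
\end{definition}

If directed cycles were allowed, then $\Delta(D)$ pieces would suffice, by K\H{o}nig's theorem. So $\dla(D)-\Delta(D)$ measures the cost of acyclicity. For graphs, the Linear Arboricity Conjecture of Akiyama, Exoo and Harary \cite{AEH} says that this cost is almost zero: $\la(G)\le\lceil(\Delta+1)/2\rceil$ for every graph $G$ of maximum degree $\Delta$. The directed parameter was studied by Nakayama and P\'eroche \cite{NP}.

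Alon \cite{Alon} proved that $\la(G)\le\Delta/2+O(\Delta\log\log\Delta/\log\Delta)$. The error term was reduced to $O(\Delta^{2/3}\log^{1/3}\Delta)$ by Alon and Spencer \cite{AS}, to $O(\Delta^{2/3-\alpha})$ for a constant $\alpha>0$ by Ferber, Fox and Jain \cite{FFJ}, and to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle \cite{LP}. As far as we know, the last is the best previous bound in terms of $\Delta$ alone. Using P\'osa rotations, Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{CDG} proved that $\la(G)\le\Delta/2+O(\log n)$, where $n=|V(G)|$. This is much stronger unless $n$ is very large compared with $\Delta$. The conjecture itself is known for some dense classes of graphs, see \cite{GKO,GS}.

We prove that a polylogarithmic error term in $\Delta$ holds for all graphs.

\begin{theorem}\label{thm-graph}
There is a constant $C$ such that every graph $G$ of maximum degree $\Delta\ge2$ satisfies
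$$\la(G)\le \Delta/2+C\log^4\Delta.$$
\end{theorem}

By orienting $G$ with in-degrees and out-degrees at most $\lceil\Delta/2\rceil$, we obtain Theorem \ref{thm-graph} from the following result.

\begin{theorem}\label{thm-digraph}
There is a constant $C$ such that for $d\ge2$, every digraph $D$ with $\Delta(D)\le d$ satisfies
$$\dla(D)\le d+C\log^4 d.$$
\end{theorem}

In \cite{ZZZ}, acyclicity is certified by an ordering of the arcs in which each arc passes a simple test. Our forests are also built in an order that certifies acyclicity, with a whole matching added at each step.

Given a digraph $D$, let $B(D)$ be the bipartite graph with parts $\{v^+:v\in V(D)\}$ and $\{v^-:v\in V(D)\}$, which has an edge $u^+v^-$ for each arc $(u,v)$. We identify this edge with the arc.

\begin{definition}
Assume $F$ is a spanning directed linear forest of $D$, where an isolated vertex counts as a path. The vertex $v^+$ is {\em free} if $d_F^+(v)=0$, and $v^-$ is {\em free} if $d_F^-(v)=0$. If a component of $F$ starts at $v$ and ends at $u$, then $\{u^+,v^-\}$ is an {\em $F$-pair}.
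\end{definition}

\begin{lem}\label{lem-pair}
Assume $M$ is a matching in $B(D)$ such that all vertices of $V(M)$ are free and $V(M)$ contains no $F$-pair. Then $F\cup M$ is a directed linear forest.
\end{lem}
\begin{proof}
As the vertices of $V(M)$ are free, $\Delta(F\cup M)\le1$. A directed cycle in $F\cup M$ would alternate between arcs of $M$ and whole components of $F$. The $F$-pair of any such component would be contained in $V(M)$.
\end{proof}

Our plan is to choose one third of the free vertices, containing no $F$-pair, to match them, and to repeat with the other two thirds. For this to work, both sets must span almost regular graphs. A random choice is not accurate enough. In $K_{d,d}$, it leaves the two sides unbalanced by about $\sqrt d$ vertices, and these become ends of paths. For expanders, regular spanning subgraphs between the classes of a vertex partition are constructed in \cite{FFJ,FFMYZ}. A general graph may have sparse cuts at all scales, and the choice has to be balanced across all of them at once.

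In Section 2, we prove a rounding lemma that achieves this balance, and collect the other tools. In Section 3, we prove the splitting theorem. In Section 4, we construct directed linear forests whose paths end in a prescribed sparse set, and prove Theorem \ref{thm-digraph}. Section 5 contains remarks and open problems.

Throughout Sections 2 to 4, $d$ is a sufficiently large integer, and
$$\ell=\log d,\qquad \eta=1/\ell.$$
The constants $C_0,C_1,\ldots$ and $\lambda$ are absolute. We write $x=y\pm z$ for $|x-y|\le z$.

\section{Rounding and approximation in regular graphs}

We first state three standard results. The first is a form of the Lov\'asz Local Lemma.

\begin{lem}\label{lem-lll}
Assume finitely many bad events are determined by independent random variables, and each event is assigned a positive integer, called its order. Assume that each event of order $m$ has probability at most $d^{-80m}$ and depends on at most $d^{20}m$ variables, and that each variable is involved in at most $d^{20m}$ events of order $m$. Then with positive probability no bad event occurs.
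\end{lem}
\begin{proof}
Give an event $E$ of order $m$ the weight $x_E=d^{-60m}$. The events involving a given variable have total weight at most $2d^{-40}$. So the product of $1-x_{E'}$ over the events $E'$ sharing a variable with $E$ is at least $\exp(-4d^{-20}m)\ge d^{-20m}$. Hence the general Local Lemma \cite{AS} applies.
\end{proof}

The second is Janson's extension of Hoeffding's inequality \cite{Janson}.

\begin{lem}\label{lem-janson}
Let $Y$ be a sum of $n$ random variables, each with values in an interval of length $c$. Assume they can be partitioned into at most $\chi$ classes of mutually independent variables. Then for $t>0$, each of the events $Y\ge \mathbb EY+t$ and $Y\le \mathbb EY-t$ has probability at most $\exp(-2t^2/(\chi nc^2))$.
\end{lem}

The third is the factor theorem for bipartite graphs, which follows from Hoffman's circulation theorem (see \cite{Schrijver}). We write $e(S,T)$ for the number of edges between disjoint sets $S$ and $T$.

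\begin{lem}\label{lem-factor}
Let $0\le g\le f$ be integers. A bipartite graph with parts $X^+,X^-$ has a spanning subgraph with all degrees in $[g,f]$ if and only if for all $S^+\subseteq X^+$ and $S^-\subseteq X^-$,
$$g|S^+|-f|S^-|\le e(S^+,X^--S^-)\quad\text{and}\quad g|S^-|-f|S^+|\le e(S^-,X^+-S^+).$$
\end{lem}

In the rest of this section, $B$ is a $b$-regular graph with $b\ge1$, vertex set $V$ and adjacency matrix $A$. We write $1_S$ for the characteristic function of $S\subseteq V$, and $\langle\cdot,\cdot\rangle$ for the standard inner product on $\mathbb R^V$. For $w\in V$, let
$$c_w(S)=\min\{|N(w)\cap S|,\ |N(w)-S|\}.$$

The next lemma says that a small set of adjustable vertices can correct all imbalances simultaneously. The remaining error is a constant per vertex, plus a boundary term.

\begin{lem}\label{lem-round}
Assume $W\subseteq V$, and $\sigma_0\in\mathbb R^V$ satisfies $|\sigma_0(v)|\le|N(v)\cap W|/2$ for each vertex $v$. Then there is $y\in\mathbb R^V$, with $y_w\in\{-\frac12,\frac12\}$ for $w\in W$ and $y_v=0$ for $v\notin W$, such that for every $S\subseteq V$,
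$$|\langle\sigma_0+Ay,1_S\rangle|\le\frac32|S|+3\sum_{w\in W}c_w(S).$$
\end{lem}
\begin{proof}
For $g\in\mathbb R^V$, let $\bar g_w$ be the average of $g$ over $N(w)$. Define $L_wg$ to be $g-\bar g_w$ on $N(w)$ and $0$ elsewhere. Then $L_w$ is an orthogonal projection. So $Q=I+\sum_{w\in W}L_w$ is symmetric and positive definite, and $\langle h,Q^{-1}h\rangle\le\langle h,h\rangle$ for all $h$.

Among all admissible $y$, choose one for which $\sigma=\sigma_0+Ay$ minimizes $\langle\sigma,Q^{-1}\sigma\rangle$. Let $g=Q^{-1}\sigma$. Assume $y_w=\frac12$. Changing $y_w$ to $-\frac12$ subtracts $1_{N(w)}$ from $\sigma$, and changes the minimized quantity by
$$-2\langle 1_{N(w)},g\rangle+\langle1_{N(w)},Q^{-1}1_{N(w)}\rangle\le-2b\bar g_w+b.$$
Hence $y_w=\frac12$ implies $\bar g_w\le\frac12$.

Let $z$ be a vertex at which $g$ attains its maximum $\mu$. Let $n$ be the number of vertices $w\in N(z)\cap W$ with $y_w=\frac12$. Then
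$$\sigma(z)=\sigma_0(z)+n-|N(z)\cap W|/2\le n.$$
On the other hand, $\bar g_w\le\mu$ for all $w$, so
$$\sigma(z)=(Qg)(z)=\mu+\sum_{w\in N(z)\cap W}(\mu-\bar g_w)\ge\mu+n\Big(\mu-\frac12\Big).$$
Therefore $\mu\le\frac32$. By symmetry, $|g(v)|\le\frac32$ for every vertex $v$.

Finally, $\langle\sigma,1_S\rangle=\langle g,1_S\rangle+\sum_{w\in W}\langle L_wg,1_S\rangle$. The entries of $L_wg$ are supported on $N(w)$, sum to zero and have absolute value at most $3$. So $|\langle L_wg,1_S\rangle|\le3c_w(S)$, and the lemma follows.
\end{proof}

There are too many vertex sets for a union bound over all cuts, even a local one. We shall replace each set by one with a short description. This idea goes back to Sapozhenko \cite{Sap}, and the proof below is the energy argument of Frieze and Kannan \cite{FK}.

\begin{definition}
For $\nu\in\mathbb Z^V$, let $\|\nu\|=\sum_v|\nu(v)|$ and $T(\nu)=\{v\in V:(A^2\nu)(v)>2b\}$.
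\end{definition}

Since $\sum_v|(A^2\nu)(v)|\le b^2\|\nu\|$, we have
\begin{equation}\label{eq-size}
|T(\nu)|\le b\|\nu\|/2.
\end{equation}

\begin{lem}\label{lem-approx}
For every $h\in\mathbb R^V$, there is $\nu\in\mathbb Z^V$ with $\|\nu\|\le16\langle h,h\rangle/b$ such that $T(\nu)$ contains every vertex $v$ with $(Ah)(v)>3b/4$ and no vertex $v$ with $(Ah)(v)<b/4$.
\end{lem}
\begin{proof}
Start with $\nu=0$, and write $r=h-A\nu/4$. While some vertex $v$ has $|(Ar)(v)|>b/4$, add the sign of $(Ar)(v)$ to $\nu(v)$. This decreases $\langle r,r\rangle$ by $|(Ar)(v)|/2-b/16\ge b/16$. So the process stops after at most $16\langle h,h\rangle/b$ steps. At that time $(A^2\nu)(v)/4=(Ah)(v)\pm b/4$ for every $v$.
\end{proof}

\section{Splitting regular bipartite graphs}

Let $q_1=1/3$ and $q_2=2/3$.

\begin{theorem}\label{thm-split}
There are constants $C_0\ge 2C_1\ge2$ for which the following holds. Assume $B$ is a $b$-regular bipartite graph with $C_0\ell^3\le b\le d$. Let $\mathcal P$ be a family of disjoint pairs, each consisting of two non-adjacent vertices from different parts of $B$. Let $\mathcal N$ be a family of sets of size at most $d$, each contained in one part of $B$, such that each vertex lies in at most $2d$ of them. Then $V(B)$ has a partition $X_1\cup X_2$ such that
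\begin{enumerate}
\item[(1)] $X_1$ contains no pair of $\mathcal P$;
\item[(2)] for $i=1,2$, $B[X_i]$ has a spanning subgraph with all degrees in $[f_i-C_1\ell^2,f_i]$, where $f_i=\lfloor(1-\eta)q_ib\rfloor$;
\item[(3)] for $i=1,2$ and $N\in\mathcal N$, $|N\cap X_i|\le(1+\eta)q_i|N|+C_1\ell^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\rho=\eta/8000$, $C_2=10^8$ and $C_1=600C_2$, and let $C_0$ be sufficiently large. Let $V=V^+\cup V^-$ be the bipartition of $B$. Let $\varepsilon_v=1$ for $v\in V^+$ and $\varepsilon_v=-1$ for $v\in V^-$.

\medskip
\noindent{\bf Step 1.} {\em A random fractional partition.}

Give each vertex $v$ a random value $\xi_v$, equal to $1$ with probability $\frac13-\frac\rho2$, to $\frac12$ with probability $\rho$, and to $0$ otherwise. Couple the two values in each pair of $\mathcal P$ so that at most one of them is non-zero. This is possible as $\frac13+\frac\rho2<\frac12$. Different pairs and unpaired vertices are treated independently, so we have one independent random variable for each pair and for each unpaired vertex. The values within one part of $B$ are mutually independent, and the values at the two ends of an edge are independent.

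Let $\zeta=\xi-\frac13$ and $W=\{v:\xi_v=\frac12\}$. Note that $\mathbb E\zeta_v=0$. For $T\subseteq V$, let $\partial T$ be the set of edges with exactly one end in $T$, and let
$$R(T)=\sum_{uv\in\partial T,\ u\in T}\varepsilon_u\zeta_u\zeta_v,\qquad Y(T)=\sum_{uv\in\partial T}\big(1_W(u)+1_W(v)\big).$$
We claim that $\xi$ can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] For each vertex $v$, $|(A\zeta)(v)|\le\rho b/4$ and $\rho b/2\le|N(v)\cap W|\le2\rho b$.
\item[(b)] Each $N\in\mathcal N$ has at most $(q_1+2\rho)|N|+C_2\ell^2$ vertices with $\xi_v>0$, and at most $(q_2+2\rho)|N|+C_2\ell^2$ vertices with $\xi_v<1$.
\item[(c)] For each $\nu\in\mathbb Z^V$ with $m=\|\nu\|\le144|V|$, the set $T=T(\nu)$ satisfies
$$|R(T)|+4Y(T)\le9\rho|\partial T|+C_2\ell^2bm.$$
\item[(d)] For the same $\nu$ and each $a\in\{0,1\}$, at least $|\partial T|/20-C_2\ell^2bm$ edges of $\partial T$ have the value $a$ at both ends.
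\end{enumerate}

By Lemma \ref{lem-janson} with $\chi=1$, each one-sided inequality in (a) fails with probability at most $\exp(-\rho^2b/8)$. Each inequality in (b) fails with probability at most $\exp(-8\rho C_2\ell^2)$. Both bounds are less than $d^{-80}$. We give these bad events order $1$.

Call $\nu\ne0$ {\em connected} if its support is connected when vertices at distance at most $5$ in $B$ are joined. Every $\nu$ is a sum of connected vectors whose supports are at distance at least $6$ from each other. As $T(\nu)$ lies within distance $2$ of the support of $\nu$, it is the union of the corresponding sets for the summands. These sets are disjoint and have no edges between them. So it suffices to ensure (c) and (d) for connected $\nu$.

Fix a connected $\nu$, and let $n=|\partial T|$, which we may assume is positive. Conditions (c) and (d) concern four sums over the edges of $\partial T$. Two of them are $R(T)+4Y(T)$ and $-R(T)+4Y(T)$, and have mean $8\rho n$. The other two have mean at least $n/10$. Each term lies in an interval of length $9$ and depends on two random variables. Each variable affects at most $2b$ terms. So the terms can be partitioned into at most $4b$ classes of independent terms. A failure requires a deviation of at least $t=\rho n+C_2\ell^2bm$ from the mean, and $t^2\ge4\rho C_2\ell^2bmn$. By Lemma \ref{lem-janson}, each of the four bad events has probability at most
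$$\exp(-2\rho C_2\ell^2m/81)\le d^{-80m}.$$
We give these events order $m$.

Such an event depends only on the values within distance $3$ of the support of $\nu$, and hence on at most $2d^3m$ variables. View $\nu$ as a multiset of $m$ signed vertices, and describe it by a depth-first traversal of a spanning tree. This has at most $2m$ steps, with at most $5d^5$ choices at each step. So at most $d^{11m}$ connected vectors with $\|\nu\|=m$ contain a given vertex in their support. It follows that each variable is involved in at most $d^{20m}$ bad events of order $m$, including those from (a) and (b). The claim follows from Lemma \ref{lem-lll}. Fix such a $\xi$.

\medskip
\noindent{\bf Step 2.} {\em Rounding.}

By (a), Lemma \ref{lem-round} applies to $W$ and $\sigma_0=A\zeta$. Let $y$ be the resulting vector. Then $\xi+y$ takes values in $\{0,1\}$. Let $X_1$ be the set where it equals $1$, and let $X_2=V-X_1$. The coupling gives (1), and (b) gives (3). It remains to prove (2).

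Fix $i\in\{1,2\}$, and write $X=X_i$, $q=q_i$, $f=f_i$ and $z=1_X-q$. Thus $z=\zeta+y$ if $i=1$, and $z=-(\zeta+y)$ if $i=2$. By (a), for each vertex $v$,
\begin{equation}\label{eq-degree}
\big||N(v)\cap X|-qb\big|=|(Az)(v)|\le2\rho b.
\end{equation}
For $S\subseteq X$, let
$$\Psi(S)=\sum_{v\in S}\varepsilon_v(Az)(v).$$
Assume $T\subseteq V$. Using $1_X=q+z$, we obtain
$$\Psi(T\cap X)=q\big(\langle Az,1_{T\cap V^+}\rangle-\langle Az,1_{T\cap V^-}\rangle\big)+\sum_{uv\in\partial T,\ u\in T}\varepsilon_uz_uz_v.$$
Here the terms $z_uz_v$ of the edges inside $T$ cancel, because the two ends of an edge have opposite signs $\varepsilon$.

For $w\in W$, one of $c_w(T\cap V^+)$ and $c_w(T\cap V^-)$ is zero, and the other is at most the number of edges of $\partial T$ at $w$. So by Lemma \ref{lem-round}, the first term has absolute value at most $\frac32|T|+3Y(T)$. Also $z_uz_v=\zeta_u\zeta_v$ unless $u$ or $v$ is in $W$, and in any case $|z_uz_v-\zeta_u\zeta_v|\le1$. So the second term is $R(T)\pm Y(T)$. Hence
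\begin{equation}\label{eq-psi}
|\Psi(T\cap X)|\le\frac32|T|+|R(T)|+4Y(T).
\end{equation}

\medskip
\noindent{\bf Step 3.} {\em Arbitrary cuts.}

Assume $S\subseteq X$, and let $\kappa=e(S,X-S)$. We show that
\begin{equation}\label{eq-main}
|\Psi(S)|\le\eta\kappa+288C_2\ell^2|S|.
\end{equation}
Apply Lemma \ref{lem-approx} to $h=1_S/q$. We obtain $\nu$ with $m=\|\nu\|\le144|S|/b$. Let $T=T(\nu)$.

Assume $v\in X$ is incident with at most $b/20$ of the $\kappa$ edges between $S$ and $X-S$. If $v\in S$, then $(Ah)(v)>3b/4$ by (\ref{eq-degree}). If $v\notin S$, then $(Ah)(v)\le3b/20<b/4$. So $v\in T$ if and only if $v\in S$. Therefore $S$ and $T\cap X$ differ in at most $40\kappa/b$ vertices.

This has two consequences. First, by (\ref{eq-degree}),
$$|\Psi(S)-\Psi(T\cap X)|\le80\rho\kappa.$$
Second, at most $41\kappa$ edges of $\partial T$ have both ends in $X$. As $X_1$ contains all vertices with $\xi_v=1$ and $X_2$ contains all vertices with $\xi_v=0$, (d) gives
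$$|\partial T|\le820\kappa+20C_2\ell^2bm.$$
Combining these with (\ref{eq-size}), (\ref{eq-psi}) and (c), we have
$$|\Psi(S)|\le80\rho\kappa+bm+9\rho|\partial T|+C_2\ell^2bm\le8000\rho\kappa+2C_2\ell^2bm.$$
This proves (\ref{eq-main}).

\medskip
\noindent{\bf Step 4.} {\em The spanning subgraph.}

We verify the condition of Lemma \ref{lem-factor} for $B[X]$, with $g=f-\lceil576C_2\ell^2\rceil$. Let $X^\pm=X\cap V^\pm$, $S^\pm\subseteq X^\pm$ and $S=S^+\cup S^-$. Let $e^+=e(S^+,X^--S^-)$ and $e^-=e(S^-,X^+-S^+)$. By symmetry, it suffices to prove that $g|S^+|-f|S^-|\le e^+$. This is trivial unless $|S^+|>|S^-|$, in which case $|S|\le2|S^+|$.

By definition, $\Psi(S)=e^+-e^--qb(|S^+|-|S^-|)$ and $\kappa=e^++e^-$. So (\ref{eq-main}) gives
$$qb(|S^+|-|S^-|)\le(1+\eta)e^++576C_2\ell^2|S^+|.$$
Multiplying by $1-\eta$, we obtain $f(|S^+|-|S^-|)\le e^++576C_2\ell^2|S^+|$, as required. This completes the proof of Theorem \ref{thm-split}.
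\end{proof}

\section{Directed linear forests with prescribed ends}

Let $C_3=3e^{12}$, and fix a constant $\lambda$ such that
\begin{equation}\label{eq-lambda}
\lambda\ge240C_3\big(70\sqrt\lambda+12C_1\big)\quad\text{and}\quad\lambda\ge20C_3C_0.
\end{equation}
Let $J=\lfloor3\ell\rfloor$.

\begin{definition}\label{def-reservoir}
Assume $D$ is a digraph with $\Delta(D)\le d$. A {\em reservoir} of $D$ is a set $Z\subseteq V(D)$, partitioned into sets $Z_j^+$ and $Z_j^-$ for $0\le j\le J$, such that the following hold.
\begin{enumerate}
\item[(R1)] Every out-neighbourhood and every in-neighbourhood of $D$ contains at least $\lambda\ell^3/20$ vertices of each of $Z_0^+,Z_0^-$, and at least $\lambda\ell^2/60$ vertices of each of $Z_j^+,Z_j^-$ for $1\le j\le J$.
\item[(R2)] For some integer $b_0$ with $d/2\le b_0\le d$, all in-degrees and out-degrees of $D-Z$ lie in $[b_0-70\sqrt\lambda\,\ell^2,\ b_0]$.
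\end{enumerate}
\end{definition}

The vertices of $Z_j^+$ will serve as first vertices of paths, and those of $Z_j^-$ as last vertices.

\begin{lem}\label{lem-forest}
If $Z$ is a reservoir of $D$, then $D$ has a directed linear forest $F$ with $d_F^+(v)=d_F^-(v)=1$ for every vertex $v\notin Z$.
\end{lem}
\begin{proof}
Let $K=(70\sqrt\lambda+12C_1)\ell^2$, and define $b_{j+1}=\lfloor(1-\eta)q_2b_j\rfloor$ for $j\ge0$. Let $r$ be the least index with $b_r<C_0\ell^3$. As $b_j\le(2/3)^jd$, we have $r\le J$.

We construct spanning directed linear forests $F_0\subseteq F_1\subseteq\cdots\subseteq F_r$. Let $U_j$ be the set of vertices $v^+$ and $v^-$ of $B(D)$, with $v\notin Z$, that are free with respect to $F_j$. Let $n_j$ be the maximum, over $z\in Z$, of the number of neighbours of $z^+$ or of $z^-$ in $U_j$. We maintain the following properties.
\begin{enumerate}
\item[(i)] $B(D)$ has a subgraph $B_j$ with vertex set $U_j$ and all degrees in $[b_j-K,b_j]$.
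\item[(ii)] Each vertex of $Z$ is incident with at most one arc of $F_j$, and is isolated in $F_j$ unless it lies in $Z_i^+\cup Z_i^-$ for some $1\le i\le j$.
\item[(iii)] $n_j/b_j+\frac14\le\frac94(1+4\eta)^j$. In particular, $n_j\le C_3b_j$.
\end{enumerate}
Let $F_0$ have no arcs, and let $B_0=B(D-Z)$. The three properties hold by (R2).

Assume $j<r$ and $F_j$ has been constructed. Delete from $B_j$ each edge that joins an $F_j$-pair. Every vertex loses at most one edge. The resulting graph is an induced subgraph of a $b_j$-regular bipartite graph $B$. Indeed, we may repeatedly take a second copy of the current graph, with its parts interchanged, and join each vertex of degree less than $b_j$ to its copy.

Let $\mathcal P$ be the family of $F_j$-pairs contained in $U_j$. Let $\mathcal N$ consist of
\begin{itemize}
\item the sets $N_B(u)-U_j$ for $u\in U_j$, which have size at most $K+1$, and
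\item the sets $N_{B(D)}(z^+)\cap U_j$ and $N_{B(D)}(z^-)\cap U_j$ for $z\in Z$.
\end{itemize}
Each vertex of $B$ lies in at most $d$ members of $\mathcal N$. Apply Theorem \ref{thm-split} to obtain $X_1$ and $X_2$, and restrict the two spanning subgraphs given by (2) to $U_j$. Call the results $H_1$ and $H_2$. So $H_i$ is a subgraph of $B_j$ with vertex set $X_i\cap U_j$ and maximum degree at most $f_i=\lfloor(1-\eta)q_ib_j\rfloor$. By (2) and (3), the degree of each vertex of $H_i$ falls short of $f_i$ by at most
$$C_1\ell^2+(1+\eta)q_i(K+1)+C_1\ell^2\le\frac34K+3C_1\ell^2\le K.$$

Let $Z^*=\{z^+:z\in Z_{j+1}^+\}\cup\{z^-:z\in Z_{j+1}^-\}$. We find a matching of $B(D)[V(H_1)\cup Z^*]$ that covers $V(H_1)$. Give each edge of $H_1$ weight $1/f_1$. Each vertex of $H_1$ then has total weight at most $1$, and lacks at most $K/f_1\le4K/b_j$. Distribute the missing weight equally over its edges to $Z^*$. By (R1), there are at least $\lambda\ell^2/60$ such edges. By (iii) and (\ref{eq-lambda}), each vertex of $Z^*$ receives total weight at most
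$$C_3b_j\cdot\frac{4K}{b_j}\cdot\frac{60}{\lambda\ell^2}\le1.$$
So we have a fractional matching that saturates $V(H_1)$. As the graph is bipartite, it has a matching $M$ that covers $V(H_1)$.

The set $V(H_1)$ contains no $F_j$-pair, by (1). Each $z\in Z_{j+1}^+\cup Z_{j+1}^-$ is isolated in $F_j$, and only one vertex of its pair $\{z^+,z^-\}$ lies in $Z^*$. So by Lemma \ref{lem-pair}, $F_{j+1}=F_j\cup M$ is a directed linear forest. We have $U_{j+1}=V(H_2)$ and $f_2=b_{j+1}$. Hence (i) holds with $B_{j+1}=H_2$, and (ii) is clear.

By (3), $n_{j+1}\le(1+\eta)q_2n_j+C_1\ell^2$. Also $b_{j+1}\ge(1-2\eta)q_2b_j\ge C_0\ell^3/2\ge C_1\ell^3$. Therefore
$$n_{j+1}/b_{j+1}\le(1+4\eta)\,n_j/b_j+\eta,$$
and (iii) follows. This completes the construction of $F_r$.

Finally, $n_r\le C_3C_0\ell^3\le\lambda\ell^3/20$. Let $Z^*=\{z^+:z\in Z_0^+\}\cup\{z^-:z\in Z_0^-\}$. Each vertex of $U_r$ has at least $\lambda\ell^3/20$ neighbours in $Z^*$, and each vertex of $Z^*$ has at most $\lambda\ell^3/20$ neighbours in $U_r$. By Hall's theorem, $U_r$ can be matched into $Z^*$. Add this matching to $F_r$. Each new arc has an end that is incident with no other arc of the forest, so no cycle is created. Now no vertex $v^+$ or $v^-$ with $v\notin Z$ is free.
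\end{proof}

Next we remove many forests in succession, using pairwise disjoint reservoirs.

\begin{lem}\label{lem-batch}
Let $k=\lfloor d/(2\lambda\ell^3)\rfloor$. Every digraph $D$ with $\Delta(D)\le d$ has $k$ arc-disjoint directed linear forests whose removal leaves a digraph $D'$ with $\Delta(D')\le d-k+1$.
\end{lem}
\begin{proof}
We may assume that $D$ is $d$-regular. Otherwise, take a copy of $D$ with all arcs reversed, and write $v'$ for the copy of $v$. Add the arc $(v,v')$ if $d_D^+(v)<d$, and the arc $(v',v)$ if $d_D^-(v)<d$. Repeating this gives a $d$-regular digraph containing $D$, and forests in it restrict to forests in $D$.

Let $p=\lambda\ell^3/d$ and $t=21\sqrt\lambda\,\ell^2$. Note that $pk\le\frac12$. Let $D_0=D$ and $V_0=V(D)$. For $i=0,1,\ldots,k$, we construct a digraph $D_i$, obtained from $D$ by removing $i$ directed linear forests, and a set $V_i\subseteq V(D)$, with the following properties.
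\begin{enumerate}
\item[(i)] All in-degrees and out-degrees of $D_i$ are $d-i$ or $d-i+1$. For the vertices of $V_i$ they are $d-i$.
\item[(ii)] If $N$ is an in-neighbourhood or an out-neighbourhood of $D_i$, then $|N\cap V_i|=(1-p)^id\pm it$.
\end{enumerate}

Assume $i<k$, and $D_i$ and $V_i$ have been constructed. Put each vertex of $V_i$ into $Z$ independently with probability $p$. Place each vertex of $Z$ independently in one of the classes of Definition \ref{def-reservoir}. The classes $Z_0^+$ and $Z_0^-$ have probability $1/4$ each, and the other classes have probability $1/(4J)$ each.

Let $N$ be an in-neighbourhood or an out-neighbourhood of $D_i$. By (ii), $|N\cap Z|$ has mean
$$p|N\cap V_i|=(1-p)^i\lambda\ell^3\pm t/2.$$
This mean is at most $\lambda\ell^3$, and $(1-p)^i\ge\frac12$. So $|N\cap Z_0^\pm|$ has mean at least $\lambda\ell^3/9$, and $|N\cap Z_j^\pm|$ has mean at least $\lambda\ell^2/25$ for $j\ge1$. By the Chernoff bound, each inequality in (R1) fails with probability at most $d^{-80}$, and so does the estimate
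\begin{equation}\label{eq-Z}
|N\cap Z|=p|N\cap V_i|\pm20\sqrt\lambda\,\ell^2.
\end{equation}
Each of these bad events depends on at most $d$ vertices, and each vertex is involved in $O(dJ)$ of them. By Lemma \ref{lem-lll}, with all events of order $1$, we may choose $Z$ so that none of them occurs.

Now $|N\cap Z|=(1-p)^i\lambda\ell^3\pm3t/2$ for every $N$. By (i), the degrees of $D_i-Z$ lie in an interval of length $3t+1\le70\sqrt\lambda\,\ell^2$, and they are at least $d/2$. So $Z$ is a reservoir of $D_i$. Let $F$ be the forest given by Lemma \ref{lem-forest}, and let $D_{i+1}=D_i-E(F)$ and $V_{i+1}=V_i-Z$.

The in-degree and out-degree of each vertex outside $Z$ drop by exactly one. Those of each vertex of $Z\subseteq V_i$ drop by at most one. So (i) holds for $i+1$. Each neighbourhood loses at most one vertex, so (ii) follows from (\ref{eq-Z}). We take $D'=D_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-digraph}]
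Let $\phi(d)$ be the maximum of $\dla(D)-d$ over all digraphs $D$ with $\Delta(D)\le d$. A greedy colouring partitions the arcs of such a digraph into at most $4d$ matchings, so $\phi(d)\le3d$. Let $d_0$ be a large constant such that Lemma \ref{lem-batch} holds for all $d\ge d_0$. For such $d$, the lemma gives
$$\phi(d)\le\phi(d')+1,\qquad\text{where } d'=d-k+1\le d\Big(1-\frac1{4\lambda\log^3d}\Big).$$
Starting from $d$, each application of this inequality reduces the logarithm of the degree by at least $1/(4\lambda\log^3d)$. So the degree is below $d_0$ after at most $4\lambda\log^4d+1$ applications. Hence $\phi(d)\le4\lambda\log^4d+1+3d_0$.
\end{proof}

\section{Some remarks and questions}

Theorem \ref{thm-graph} does not settle the Linear Arboricity Conjecture. For graphs with $\log n=o(\log^4\Delta)$, the bound of \cite{CDG} remains the better one.

The four logarithms in our bound have separate sources. One comes from counting the vectors $\nu$ in Theorem \ref{thm-split}. One comes from the choice $\eta=1/\log d$, which is needed because a fraction $\eta$ of the edges is discarded at each split. One is the number of splits needed for a single forest. The last comes from summing the losses as the degree decreases. The error in Lemma \ref{lem-round} is only a constant per vertex, which suggests the following intermediate step towards the conjecture.

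\begin{question}
Is there a constant $C$ such that $\dla(D)\le\Delta(D)+C$ for every digraph $D$?
\end{question}

The bound of Lang and Postle \cite{LP} also holds when each edge must receive a colour from its own list. Our proof does not give this, because every forest is chosen from the whole of the remaining digraph.

\begin{question}
Is there a constant $C$ with the following property? If $G$ has maximum degree $\Delta\ge2$ and each edge has a list of at least $\Delta/2+C\log^C\Delta$ colours, then the edges can be coloured from their lists so that each colour class is a linear forest.
\end{question}

An attractive feature of the orientations in \cite{ZZZ} is that they come with simple colouring algorithms. In our proof, Lemma \ref{lem-round} needs only a local optimum, and the matchings and spanning subgraphs can be found by network flows. However, Step 1 in the proof of Theorem \ref{thm-split} involves exponentially many bad events, and we have not tried to make it constructive.

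\begin{question}
Can a decomposition as in Theorem \ref{thm-digraph} be found in polynomial time?
\end{question}

\end{document}
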